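\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Blow-up for hard spheres and polyatomic gases]{Finite-time blow-up of the Boltzmann equation for hard spheres and polyatomic gases with polynomial tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Boltzmann equation in $\R^3$ for monatomic hard spheres, and for polyatomic gases with hard-sphere scaling and any number $\delta\ge2$ of internal degrees of freedom. We find an open set of data with finite mass, energy and entropy for which the problem is locally well-posed in a polynomially weighted $L^\infty$ space, but no global solution respecting the conservation laws exists in that space. For other smooth data, with infinite total energy but bounded hydrodynamic densities, even the collision frequency cannot stay bounded. For hard spheres the order of decay can be any $k\in(5,6)$, and $6$ is the exact threshold for the mechanism. Rapidly decaying data are not covered. The main step is to show that any sufficiently concentrated cloud of gas, whatever its shape, multiplies fast particles at almost the largest rate that conservation of energy allows.
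\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textit{The Boltzmann equation} governs the density in phase space of a dilute gas whose molecules collide in pairs. For a polyatomic gas this density $F(t,x,v,I)$ depends on the position $x\in\R^3$, the velocity $v\in\R^3$ and the internal energy $I\ge0$. We use the Borgnakke--Larsen model \cite{BL,BDLP} with $\delta\ge2$ internal degrees of freedom and the transition function
\[
B=C\Big(\frac{|v-v_*|^2}{4}+I+I_*\Big)^{\frac{2-\alpha}{2}},
\]
as in \cite{DLpoly,KoSon}. We take $\alpha=1$, which is the scaling of hard spheres. The monatomic hard-sphere gas is included as the case $\delta=0$, in which the variable $I$ is absent.

To treat both gases together, put $f=I^{1-\delta/2}F$ (or $f=F$ if $\delta=0$), and
\[
z=(v,I),\qquad dz=I^{\delta/2-1}dIdv,\qquad |z|^2=|v|^2+2I,\qquad d=3+\delta .
\]
For $\delta=0$ we have $z=v$ and $dz=dv$. Let $g=g(z,z_*)=(|v-v_*|^2+4I+4I_*)^{1/2}$. A collision turns $(z,z_*)$ into $(z',z'_*)$, where
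\[
v',v'_*=\frac{v+v_*}{2}\pm\frac g2\sqrt R\,\omega,\qquad I'=r(1-R)\frac{g^2}4,\qquad I'_*=(1-r)(1-R)\frac{g^2}4 .
\]
The symbol $\E$ denotes the average over $(\omega,r,R)\in\mathbb S^2\times[0,1]^2$ for the probability measure proportional to $(r(1-r))^{\delta/2-1}(1-R)^{\delta-1}R^{1/2}d\omega drdR$. If $\delta=0$, then $R=1$ and $\omega$ is uniform. After $f$ is multiplied by a constant, the equation reads
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q_+(f,f)-\nu[f]f,\qquad f|_{t=0}=f_0,
\end{equation}
where
\[
Q_+(h,f)(z)=\int g\,\E\big[h(z')f(z'_*)\big]dz_*,\qquad \nu[f](z)=\int g\,f(z_*)dz_* .
\]
We write $\rho[f]=\int fdz$. The measure $g\,dzdz_*\E$ is invariant under the exchange of $z'$ with $z'_*$, and under the exchange of the primed with the unprimed pair \cite{BDLP}. In particular
\begin{equation}\label{weak}
\int Q_+(h,f)\phi\,dz=\iint h(z)f(z_*)\,g\,\E[\phi(z')]\,dzdz_* .
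\end{equation}
Collisions conserve $1$, $v$ and $|z|^2$. For $T>0$, the function
\[
\Psi_T(t,x,z)=|x+(T-t)v|^2+2(T-t)^2I
\]
is therefore a collision invariant, and $(\partial_t+v\cdot\nabla_x)\Psi_T=-4(T-t)I$. This leads to conservation of mass and to the virial inequality (compare \cite{Perthame}):
\begin{equation}\label{laws}
\iint f(t)\,dxdz=\iint f_0\,dxdz,\qquad \iint f(t)\Psi_T(t)\,dxdz\le\iint f_0\Psi_T(0)\,dxdz\quad(t\le T).
\end{equation}

Global solutions for general data are known only in the renormalized sense of DiPerna and Lions \cite{DiPL}, and nonuniqueness from rough data has been announced in \cite{OpenAI}. Bounded global solutions exist near vacuum \cite{IS,BT} and near a Maxwellian, also with polynomial tails \cite{GMM,BG}. Duan, Huang, Wang and Yang \cite{DHWY} allowed a large amplitude under smallness conditions of integral type. For the polyatomic gas, Duan and Li \cite{DLpoly} solved the problem near equilibrium, and Ko and Son \cite{KoSon} treated arbitrary amplitude with small relative entropy. As the latter authors point out, the question behind these works is whether the problem is well-posed for large data with no smallness at all.

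Several recent papers bear on this question. Zhu \cite{Zhu} answered it positively for hard spheres in one space dimension, and \cite{HJKLP} gives a conditional theory in three dimensions. In the opposite direction, Euler implosions have been lifted to singular solutions for kernels $|v-v_*|^\gamma$ with $\sqrt3<\gamma\le2$. This was done for the Landau equation in \cite{BCGJVY} and for the cutoff Boltzmann equation in \cite{JSWZZ}. Golding, Henderson and Silvestre \cite{GHS} showed that the known implosions cannot be lifted in this way to monatomic hard spheres. They also proved that polynomial decay of sufficiently high order persists for a short time for all data.

In this paper we show that large data can produce breakdown in finite time for the three-dimensional hard-sphere equation, and for its polyatomic version with every $\delta\ge2$. The mechanism is kinetic and uses no fluid singularity. To our knowledge, this is the first such result for hard spheres from smooth data for which the problem is locally well-posed. It requires velocity tails of low polynomial order; its limits are described after Corollary \ref{cor}.

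\subsection{Main results and scheme of the proof}
A \emph{solution} on $[0,t_1]$ is a continuous function $f\ge0$ such that
\begin{equation}\label{freq}
\sup_{0\le t\le t_1,\ x\in\R^3}\int(1+|z|)f(t,x,z)\,dz<\infty
\end{equation}
and
\begin{equation}\label{mild}
f(t,x,z)=e^{-N(0,t)}f_0(x-tv,z)+\int_0^te^{-N(s,t)}Q_+(f,f)(s,x-(t-s)v,z)\,ds,
\end{equation}
where $N(s,t)=\int_s^t\nu[f](s',x-(t-s')v,z)ds'$. Condition \eqref{freq} says that the density and the collision frequency at $z=0$ are bounded. A solution is \emph{admissible} if it satisfies \eqref{laws} for every $T$; the inequality is void when its right side is infinite. This excludes the spontaneous creation of energy, which occurs even for homogeneous hard spheres \cite{LW}.

Let $X_k$ be the space of continuous functions with finite norm
\[
\|f\|_k=\sup_{x,z}\frac{|f(x,z)|}{w_k(x,z)},\qquad w_k=\la x,z\ra^{-k},\qquad \la x,z\ra=(1+|x|^2+|z|^2)^{1/2}.
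\]
If $k>d+2$, nonnegative elements of $X_k$ have bounded mass, energy and entropy densities, and free transport keeps these densities bounded for all time. The \emph{optical depth} $D(f_0)$ is the supremum of the integrals of $\rho[f_0]$ along straight lines.

\begin{theorem}\label{local}
Let $k>d+2$. There is $\e_0=\e_0(k,\delta)>0$ with the following property. If $0\le f_0\in X_k$ and $D(f_0)<\e_0$, then on some interval $[0,\hat t\,]$ the problem \eqref{BE} has a unique solution bounded in $X_k$. It is admissible if $\iint f_0(1+\Psi_T(0))<\infty$ for some $T$. If $\delta=0$ and $k>6$, no condition on $D(f_0)$ is needed.
\end{theorem}

Now let $d+2<k<d+3$, and set
\[
b=\frac{d+3-k}{d-\frac12}\in\Big(0,\frac25\Big).
\]
For $T>0$, consider two families of particles that pass near the origin at times close to $T$:
\[
\Omega_1=\big\{|x+Tv|\le\log|z|\big\},\qquad
\Omega_2=\big\{|x\times v|\le|v|\log|z|,\ \ \Psi_T(0,x,z)\le|z|^{2-2b}\big\}.
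\]
We say that $f_0$ has a \emph{full tail on} $\Omega_j$ if, for some $c>0$, we have $f_0\ge c|z|^{-k}$ on $\Omega_j\cap\{|z|\ge1/c\}$.

\begin{theorem}\label{main}
Let $\delta=0$ or $\delta\ge2$, and let $d+2<k<d+3$. There is $c_0=c_0(k,\delta)>0$ such that the following holds. Suppose that $0\le f_0\in X_k$ has finite mass and that, for some $T>0$,
\begin{equation}\label{virial}
\iint f_0\Psi_T(0)\,dxdz<c_0\Big(\iint f_0\,dxdz\Big)^2 .
\end{equation}
\begin{enumerate}
\item[(a)] If $f_0$ has a full tail on $\Omega_1$, no admissible solution on $[0,T]$ is bounded in $X_k$.
\item[(b)] If $f_0$ has a full tail on $\Omega_2$, there is no admissible solution on $[0,T]$ at all.
\end{enumerate}
\end{theorem}

The hypotheses of the two theorems are compatible. Let $Y_k=X_k\cap L^1(\la x,z\ra^2dxdz)$. Nonnegative elements of $Y_k$ have finite mass, energy and entropy.

\begin{corollary}\label{cor}
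Let $d+2<k<d+3$, and let $T$ be large enough.
\begin{enumerate}
\item[(a)] The data in $Y_k$ satisfying $D(f_0)<\e_0$ and \eqref{virial} form a nonempty open subset of the nonnegative cone. For an open and dense subset of these data, which contains smooth functions, the local solution cannot be continued to time $T$ as an admissible solution bounded in $X_k$.
\item[(b)] There is a smooth $f_0\in X_k$ of finite mass whose local solution cannot be continued to time $T$ as an admissible solution with bounded collision frequency. In particular, it has no admissible continuation with bounded mass and energy densities.
\item[(c)] There is a nonnegative $f_0\in Y_k$ with no admissible solution bounded in $X_k$ on any time interval. Hence the exponent $6$ in Theorem \ref{local} cannot be lowered.
\end{enumerate}
\end{corollary}

The breakdown is a large-data effect: if $f_0$ is multiplied by a small enough constant, the solution exists on all of $[0,T]$ (see Section \ref{sec:local}). We should also say what is not proved. As in other virial arguments \cite{Glassey}, we show that the solution cannot be continued, and we do not describe it at the time of breakdown. We do not claim that the density becomes unbounded. The data in (b) have infinite total energy, and in (a) the solution may well continue in a space with a weaker weight. The large-data problem for Gaussian or rapidly decaying data, which is the setting of \cite{KoSon}, is not settled here.

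We now outline the proof. A fast particle that hits a slow one shares its energy with it. For $\beta<2$ this increases the sum of $|z|^\beta$ by a definite factor. In an unbounded medium the resulting cascade carries a constant flux of energy and has the spectrum $|z|^{-d-3}$; such power laws are familiar in physics \cite{Corngold,BMM}. For hard spheres, the same exponent $6$ is the threshold in the weighted estimates of \cite{BG}.

In a bounded cloud, multiplication competes with escape, as it does in a nuclear reactor. With hard-sphere scaling the mean free path of a fast particle does not depend on its speed, so the outcome is the same at all high energies. A thin cloud is subcritical, and this gives Theorem \ref{local}. Condition \eqref{virial} forces the cloud to be thick at time $T$.

The difficulty is that \eqref{laws} gives no information on the shape of the cloud, which could be porous at many scales. Lemma \ref{trap} shows that the shape does not matter: the condition
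\[
\int_{|x|<a}\rho\,dx\ge C_\beta a^2
\]
alone makes the cloud supercritical for the weight $|z|^\beta$. Lemma \ref{cascade} turns this into a lower bound for the nonlinear solution. Particles entering at speed $W$ produce at least $c(W/U)^{\beta+1}$ times their own density at a lower speed $U$. For $\beta$ near $2$ this is incompatible with the decay $|z|^{-k}$.

\medskip
\noindent\textbf{Notations.} We write $\la x\ra=(1+|x|^2)^{1/2}$, $B_a=\{|x|<a\}$ and $g(z)=g(z,0)$. Dilations act by $sz=(sv,s^2I)$. With $\Sigma=\{|z|=1\}$ and $\hat z=|z|^{-1}z$, we have polar coordinates $dz=s^{d-1}ds\,d\zeta$, $\zeta\in\Sigma$. The group $O(3)$ acts on the velocity component. For $v\ne0$ we put $\hat v=v/|v|$.

\section{Preliminaries}

\subsection{The collision kernel}
The triangle inequality gives
\begin{equation}\label{g}
|z|-|z_*|\le g(z,z_*)\le g(z)+g(z_*),\qquad |z|\le g(z)\le\sqrt2\,|z| .
\end{equation}
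Let $\delta\ge2$. The change of variables $(\omega,r,R)\mapsto(v',I')$ shows that the law of $z'$ has the following density with respect to $dz'$:
\begin{equation}\label{dens}
q(z,z_*;z')=c_\delta\,g^{-2\delta-1}(I'_*)^{\delta/2-1}\one_{\{I'_*>0\}},\qquad I'_*=\frac{g^2}4-\Big|v'-\frac{v+v_*}2\Big|^2-I' .
\end{equation}
In particular $gq\le Cg^{1-d}$. For $\delta=0$ we use Carleman's formula instead:
\begin{equation}\label{carl}
Q_+(h,f)(v)=\frac1\pi\int\frac{f(y_*)}{|v-y_*|}\int_{v+(v-y_*)^\perp}h(y)\,dS(y)\,dy_* .
\end{equation}

\subsection{Pointwise estimate on the gain term}
Let $Q_>$ be defined like $Q_+$, with the additional factor $\one_{\{|z'|\ge|z'_*|\}}$. By symmetry, $Q_+(f,f)=2Q_>(f,f)$. Let $\mathcal C_\eta=\{|v|<\eta|z|\}$.

\begin{lemma}\label{gain}
Let $m,n>d+1$, $0<\eta<1$ and $f\ge0$. Then
\begin{align}
Q_>(w_m,f)&\le Cw_m\big(|z|\rho[f]+\|f\|_n\big),\label{gain1}\\
Q_>(w_m\one_{\mathcal C_\eta},f)&\le C\eta^{3/d}w_m\big(|z|\rho[f]+\|f\|_n\big),\label{gain2}
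\end{align}
with $C$ independent of $\eta$. If $\delta=0$ and $m>6$, there is $\theta_m<1$ such that
\begin{equation}\label{gain3}
2Q_>(w_m,f)\le w_m\big(\theta_m\nu[f]+C\|f\|_n\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Lambda=\la x,z\ra$. Since $n>d+1$, we have $\la x\ra\rho[f]+\int|z|fdz\le C\|f\|_n$. By \eqref{g}, it follows that
\begin{equation}\label{nulow}
|z|\rho[f]\le\nu[f]+C\|f\|_n .
\end{equation}
If $z$ is produced by a pair $(y,y_*)$ with $|y|\ge|y_*|$, then $|y|\ge|z|/\sqrt2$.

Let $\delta\ge2$. By \eqref{dens},
\[
Q_>(h,f)(z)\le C\int f(y_*)\int_{|y|\ge|z|/\sqrt2}h(y)\,g(y,y_*)^{1-d}\,dy\,dy_* .
\]
The set $\{y:g(y,y_*)\le s\}$ has measure at most $Cs^d$, so $\int_Eg(y,y_*)^{1-d}dy\le C|E|^{1/d}$ for every set $E$. Apply this to the shells $2^{j-1}\Lambda\le\la x,y\ra\le2^j\Lambda$, $j\ge0$. Each has measure at most $C(2^j\Lambda)^d$, and its intersection with $\mathcal C_\eta$ has measure at most $C\eta^3(2^j\Lambda)^d$. Summing over $j$ gives \eqref{gain1} and \eqref{gain2}.

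Let $\delta=0$, so that $\mathcal C_\eta$ is empty. Use \eqref{carl} and fix $0<\e<1$. If $|v|\le\la x\ra$ or $|y_*|\ge\e|v|$, then $\la x,y_*\ra\ge c_\e\Lambda$. The integral of $w_m$ over the relevant part of the plane is at most $C\Lambda^{2-m}$, so these terms contribute at most $C_\e\Lambda^{2-m}\Lambda^{2-n}\|f\|_n\le C_\e w_m\|f\|_n$.

In the remaining case, both $|v-y_*|$ and the distance of the plane from the origin are at least $(1-\e)|v|$. The integral of $w_m$ over the plane is then at most $\frac{2\pi}{m-2}((1-\e)\Lambda)^{2-m}$. Since $\Lambda^2/|v|\le|v|+\la x\ra$, we obtain
\[
2Q_>(w_m,f)\le\frac{4(1-\e)^{1-m}}{m-2}\,w_m|v|\rho[f]+C_\e w_m\|f\|_n .
\]
This proves \eqref{gain1}. Together with \eqref{nulow} it proves \eqref{gain3}, if $\e$ is small.
\end{proof}

\subsection{The operator $\K$}
Fix $\beta\in(1,2)$. The operator $\K$ describes one collision of a fast particle with a slow one.

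\begin{lemma}\label{K}
There are $\eta>0$, $L>2$, a compact $O(3)$-invariant set $\Sigma_0\subset\Sigma\cap\{|v|\ge\eta\}$, and a bounded $O(3)$-invariant kernel $K\ge0$ on $\Sigma\times\Sigma_0$, with the following properties. Write $\K\phi(\zeta)=\int_{\Sigma_0}K(\zeta,\zeta')\phi(\zeta')d\zeta'$ and
\[
\mathcal G=\big\{(z,z'):\hat z'\in\Sigma_0,\ \ |z|/L\le|z'|\le(1-1/L)|z|\big\}.
\]
\begin{enumerate}
\item[(i)] For each $\e>0$ there is $\e'>0$ such that, for $|z_*|\le\e'|z|$ and all Borel functions $\phi\ge0$,
\[
2g(z,z_*)\,\E\big[\one_{\mathcal G}(z,z')|z'|^\beta\phi(\hat z')\big]\ge(1-\e)\,g(z)|z|^\beta\,\K\phi(\hat z).
\]
\item[(ii)] $\int_{O(3)}K(O\zeta,\zeta')dO\ge c>0$ for all $\zeta\in\Sigma$ and $\zeta'\in\Sigma_0$.
\item[(iii)] $\inf\K1>1$. If $\delta\ge2$, then $K\ge c>0$ on $\Sigma_0\times\Sigma_0$. If $\delta=0$, then $\Sigma_0=\mathbb S^2$ and $K$ is a function of $\zeta\cdot\zeta'$.
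\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may take $z=\zeta\in\Sigma$.

Let $\delta=0$ and $\eta=1$. For $v_*=0$, the velocity $v'$ is uniform on the sphere with diameter $[0,\zeta]$. Its direction $\zeta'$ has density $\pi^{-1}(\zeta\cdot\zeta')_+$, and $|v'|=\zeta\cdot\zeta'$. Set
\[
K(\zeta,\zeta')=\frac2\pi(\zeta\cdot\zeta')^{\beta+1}\one_{\{2/L\le\zeta\cdot\zeta'\le1-2/L\}} .
\]
As $L\to\infty$, the constant $\K1$ tends to $4/(\beta+2)>1$. This gives (ii) and (iii). A ray with $\zeta\cdot\zeta'\ge2/L$ crosses the sphere transversally at $(\zeta\cdot\zeta')\zeta'$. By the implicit function theorem, it crosses the sphere with diameter $[v_*,\zeta]$ at a nearby point when $v_*$ is small. The modulus of this point and the corresponding density of directions converge uniformly as $v_*\to0$. This gives (i).

Let $\delta\ge2$ and $\Sigma_0=\Sigma\cap\{|v|\ge\eta,\ I\ge\eta\}$, where $\eta\le1/4$. With $I'_*$ evaluated at $(z,z_*,z')=(\zeta,0,s\zeta')$, set
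\[
K(\zeta,\zeta')=2\int_{1/L}^{1-1/L}s^{\beta+d-1}q(\zeta,0;s\zeta')\one_{\{I'_*\ge1/L\}}\,ds .
\]
The function $q$ is continuous and positive where $I'_*>0$, so (i) follows by compactness.

For $z_*=0$ we have $|z'|^2+|z'_*|^2=1$. Hence $2\E|z'|^\beta=\E[|z'|^\beta+|z'_*|^\beta]>1$, and the left side is continuous in $\zeta\in\Sigma$. The density $q(\zeta,0;\cdot)$ is uniformly bounded, and $I'_*$ has the same law as $I'$. The truncations in the definition of $K$ therefore remove a uniformly small probability if $\eta$ is small and $L$ is large. Thus $\inf\K1>1$.

Finally, $I'_*\ge I+v\cdot v'-s^2$. Take $\eta/16\le s\le\eta/8$ and $L\ge100/\eta^2$. If $I\ge\eta$, then $I'_*\ge\eta/2$, which completes (iii). If $I<\eta$ and $\hat v\cdot\hat v'\ge1/2$, then $|v|^2\ge1/2$ and $I'_*\ge\eta^2/80$. The two cases together give (ii).
\end{proof}

We next normalize $\K$ on $\Sigma_0$. If $\delta\ge2$, its kernel lies between two positive constants. By Jentzsch's theorem \cite{Birkhoff}, it has right and left eigenfunctions $\phi_0,\phi_0^*$ which are bounded above and below by positive constants. They are unique up to multiples, and hence $O(3)$-invariant. Their eigenvalue satisfies $\lambda_0\ge\inf\K1>1$. If $\delta=0$, we take $\phi_0$ and $\phi_0^*$ constant, with $\lambda_0=\K1$. In both cases we normalize $d\mu=\phi_0\phi_0^*d\zeta$ to be a probability measure and put
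\[
\M\phi=\frac{\K(\phi_0\phi)}{\lambda_0\phi_0}.
\]
Then $\M$ is a Markov operator that preserves $\mu$, and its density $M$ with respect to $\mu$ is bounded. The measure $\mu$ is invariant under the reflection $J:(v,I)\mapsto(-v,I)$. Moreover:
\begin{itemize}
\item If $\delta\ge2$, then $M$ is bounded below by a positive constant.
\item If $\delta=0$, then $\M$ is self-adjoint, commutes with $J$, and has norm $\theta<1$ on functions of mean zero. Indeed, its eigenvalue on spherical harmonics of degree $j\ge1$ is an average of the $j$th Legendre polynomial over a compact subinterval of $(0,1)$. These averages have modulus less than $1$ and tend to $0$.
\end{itemize}

\section{A priori estimate}

Throughout this section $\beta$ is fixed, and $\eta,L,\K$ are those of Lemma \ref{K}.

\subsection{Trapping estimate}
Let $n\ge0$ be a bounded Borel function supported in $\overline{B_a}$. It represents the density of a medium at rest. For $\zeta\in\Sigma_0$, put $\kappa=g(\zeta)/|v|\in[1,\sqrt2/\eta]$, and define the free flight operator
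\[
P\phi(x,\zeta)=\int_0^\infty\kappa\,n(x+l\hat v)\exp\Big(-\kappa\int_0^ln(x+l'\hat v)dl'\Big)\phi(x+l\hat v,\zeta)\,dl .
\]
Let $p=1-P1$ be the probability of escape. In this subsection we write $[\phi]=\iint\phi\,n\,dxd\mu$.

Reversing the flight shows that the adjoint of $P$ in $L^2(n\,dxd\mu)$ is $P^*=JPJ$. In particular $P^*1=1-Jp$, and $P$ is a contraction. The integral of $np$ along any line parallel to $v$ is at most $1/\kappa\le1$. Hence
\begin{equation}\label{escape}
[p]=[Jp]\le\pi a^2 .
\end{equation}

\begin{lemma}\label{trap}
There are $\vartheta\in(0,1)$ and $C_\beta>0$, depending only on $\beta$ and $\delta$, with the following property. If $\int n\,dx\ge C_\beta a^2$, then there is a bounded Borel function $\phi\ge0$ on $\R^3\times\Sigma_0$ such that
\[
\phi\le\vartheta\,\K P\phi\qquad\text{and}\qquad[P\phi]>0 .
\]
\end{lemma}

\begin{proof}
Fix $1<\lambda<\lambda_0$, with $\lambda\theta<1$ if $\delta=0$. For $0<\e<1/\lambda$, iterate the monotone map
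\[
\varphi\mapsto\min\{1,\lambda\max(\e,\M P\varphi)\},
\]
starting from $\varphi=1$. The iterates decrease to a fixed point $\varphi=\varphi_\e$, which is nondecreasing in $\e$. Put
\[
u=P\varphi,\qquad\bar u(x)=\int u\,d\mu,\qquad S=\max(\e,\M u),\qquad A=\{x:\bar u(x)<c_1\},
\]
where $c_1=1/(\lambda\sup M)$. Then $\e\le S\le\varphi\le1$ everywhere, and $\varphi=\lambda S$ on $A$. With $\Gamma(x)=1+(\lambda-1)\one_A(x)$, this gives
\begin{equation}\label{super}
\varphi\ge\Gamma S\ge\Gamma\M P\varphi .
\end{equation}
We claim that, with $C'$ independent of $\e$, $n$ and $a$,
\begin{equation}\label{hardy}
\int_An\,dx\le C'a^2 .
\end{equation}
The lemma follows from this claim. Indeed, with $C_\beta=2C'$ we get $[P\varphi_\e]\ge c_1C'a^2$. As $\e\to0$, the functions $\varphi_\e$ decrease to a function $\varphi_0$ with $\varphi_0\le\lambda\M P\varphi_0$ and $[P\varphi_0]>0$. We then take $\phi=\phi_0\varphi_0$ and $\vartheta=\lambda/\lambda_0$.

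\smallskip
\textbf{Case 1.} ($\delta\ge2$) We take logarithms, as in the Donsker--Varadhan principle \cite{DV}. Put $\bar S=\max(\e,\bar u)$ and $\bar p=\int p\,d\mu$. Since $M$ is bounded above and below, we have $C^{-1}\bar S\le S\le C\bar S$. The function $\tilde u=u+p\bar S$ therefore satisfies
\[
\M\tilde u\le S+C\bar p\bar S\le S(1+C^2\bar p).
\]
Jensen's inequality, applied first to the flight and then to $\M$, gives
\[
\log\tilde u\ge P\log\varphi+p\log\bar S,\qquad\int\log\M\tilde u\,d\mu\ge\int\log\tilde u\,d\mu .
\]
All these logarithms are bounded. We integrate against $n\,dx$ and use \eqref{super}:
\[
[\log S]+C^2[p]\ge\big[(1-Jp)(\log S+\one_A\log\lambda)\big]+[p\log\bar S].
\]
Since $\bar S$ depends only on $x$ and $\mu$ is invariant under $J$, the last term equals $[(Jp)\log\bar S]$. Thus
\[
\log\lambda\,\big[\one_A(1-Jp)\big]\le C^2[p]+\big[(Jp)\log(S/\bar S)\big]\le(C^2+\log C)[p].
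\]
Now \eqref{hardy} follows from \eqref{escape}.

\smallskip
\textbf{Case 2.} ($\delta=0$) Here $M$ vanishes on a large set, so we use a symmetrization related to the even-parity method of neutron transport \cite{Vlad}. By \eqref{super} and $\e\le\varphi\le1$, the powers of $\Gamma\M P$ are bounded on $L^\infty$. The same holds for the adjoint $JP\Gamma\M J$, because $(P\Gamma\M)^j=P(\Gamma\M P)^{j-1}\Gamma\M$. By interpolation, the powers are bounded on $L^2(n\,dxd\mu)$. Hence $1-s\Gamma\M P$ is invertible on this space for $0\le s<1$.

The operator $P_0=JP$ is a self-adjoint contraction. Write $\M J=\Pi+G$, where $\Pi$ is the average over $\zeta$. Then $G$ is self-adjoint, $G\Pi=\Pi G=0$ and $\|G\|\le\theta$. Both $\Pi$ and $G$ commute with $\Gamma$. Put
\[
G_s=s\Gamma G,\qquad H_s=\sum_{j\ge0}(G_sP_0)^jG_s,\qquad T_s=P_0(1-G_sP_0)^{-1}=P_0+P_0H_sP_0 .
\]
These operators are self-adjoint, $H_s1=0$, and $\|H_s\|\le\lambda\theta/(1-\lambda\theta)$. We have the factorization
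\[
1-s\Gamma\M P=(1-s\Gamma\Pi T_s)(1-G_sP_0).
\]
So $1-sV^2T_s$ is invertible, where $V=\Gamma^{1/2}\Pi$, and therefore so is $1-sVT_sV$. The latter operator is self-adjoint, depends continuously on $s$, and is the identity at $s=0$. It is consequently positive for all $s<1$. We test it on the function $\Gamma^{-1/2}$ and use $P_01=1-Jp$:
\[
[\Gamma^{-1}]\ge s\,[T_s1]=s\big([1]-[p]+[(Jp)H_s(Jp)]\big)\ge s\Big([1]-\frac{[p]}{1-\lambda\theta}\Big).
\]
Letting $s\to1$, we find $(1-1/\lambda)\int_An\le[p]/(1-\lambda\theta)$. By \eqref{escape}, this is \eqref{hardy}.
\end{proof}

\subsection{Cascade estimate}
For $0<H\le W^2$, let
\[
\mathcal S=\{W\le|v|\le2W,\ I\le H\},\qquad\text{so that}\quad|\mathcal S|=cW^3H^{\delta/2}.
\]
On this set $W\le|z|\le3W$.

\begin{lemma}\label{cascade}
Let $f$ be a solution on $[0,T]$ with bounded total mass, and assume that
\begin{equation}\label{thick}
\int_{B_a}\rho[f](T,x)\,dx>C_\beta a^2 .
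\end{equation}
Then there are positive constants $c,C_1,U_0,\ell_0$, depending on $f$, such that the following holds. Let $U_0\le U\le W$ and $C_1/U\le\ell\le\ell_0$. If
\begin{equation}\label{beam}
f_0(x-tv,z)\ge\xi\qquad\text{on }\ \mathcal Z=[T-2\ell,T-\ell]\times B_a\times\mathcal S,
\end{equation}
then
\begin{equation}\label{casc}
\int_{T-2\ell}^T\int_{B_a}\int_{U/L\le|z|\le U}f\,dzdxdt\ge c\,\ell\,\xi\,|\mathcal S|\Big(\frac WU\Big)^{\beta+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ bound the total mass and the quantity in \eqref{freq}. The mass density of $\{|z|>R_*\}$ is at most $A/R_*$. Since $f$ is continuous, so is $\rho=\rho[f]$.

\smallskip
\textbf{Step 1.} (Freezing the medium) Choose $\e>0$ so small that
\[
n=(\rho(T,\cdot)-\e)_+\one_{B_a}\quad\text{satisfies}\quad\int n\ge C_\beta a^2,\qquad\text{and}\qquad(1-\e)e^{-6\e a/\eta}\ge\vartheta .
\]
Choose $\ell_0<T/2$ such that $|\rho(t,x)-\rho(T,x)|\le\e/2$ on $[T-2\ell_0,T]\times B_a$, and let $R_*=2A/\e$. If $U_0$ is large, then on this cylinder, by \eqref{g},
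\begin{equation}\label{frozen}
\int_{|z_*|\le R_*}f\,dz_*\ge n,\qquad\nu[f](z)\le g(z)(n+2\e)\quad\text{for }|z|\ge U_0/L .
\end{equation}
We also require $R_*<\min(1,\e')U_0$, with $\e'$ from Lemma \ref{K}(i). Let $\phi$ be given by Lemma \ref{trap}, extended by zero outside $\Sigma_0$, and put
\[
\Phi=n(x)g(z)|z|^\beta\phi(x,\hat z),\qquad\tilde\Phi=\vartheta\,n(x)g(z)|z|^\beta\,\K P\phi(x,\hat z).
\]
Then $\Phi\le\tilde\Phi$.

\smallskip
\textbf{Step 2.} (One generation) Let $h\ge0$ be supported in $[T-2\ell,T]\times B_a\times\{|z|\ge U\}$. Define
\[
\mathcal Th(t,x,z)=\one_{B_a}(x)\int_0^te^{-N(s,t)}\int2g\,\E\big[h(z')f(z'_*)\one_{\{|z'_*|\le R_*\}}\one_{\mathcal G}(z',z)\big]dz_*\,ds,
\]
where $h$ and $f$ are evaluated at $(s,x-(t-s)v)$. The operator $\mathcal T$ is linear and positive. Since $U>R_*$, the symmetry between $z'$ and $z'_*$ shows that $\mathcal Th$ is at most the last term of \eqref{mild} whenever $h\le f$.

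A particle with $\hat z\in\Sigma_0$ crosses $B_a$ in time at most $2a/(\eta|z|)$. Put $C_0=2aL/\eta$ and $C_1=LC_0$. For $(z,z')\in\mathcal G$ with $|z|\ge U$, we have
\begin{equation}\label{time}
\frac{C_0}{|z|}+\frac{2a}{\eta|z'|}\le\frac{C_0}{|z'|}\le\frac{C_1}U\le\ell .
\end{equation}
Suppose that $h$ is also supported in $\{t\le T-\ell+C_0/|z|\}$. By \eqref{time}, so is $\mathcal Th$, and every flight counted in $\mathcal Th$ leaves $B_a$ before time $T$.

By Fubini's theorem and the collision symmetries,
\[
\iiint\Phi\,\mathcal Th=\iiint h(s,y,z)\int_{|z_*|\le R_*}f(s,y,z_*)\,2g\,\E\big[\one_{\mathcal G}(z,z')\,\mathcal U(s,y,z')\big]dz_*\,dzdyds,
\]
where
\[
\mathcal U(s,y,z')=\int_0^{T-s}\exp\Big(-\int_0^\tau\nu[f](s+\tau',y+\tau'v',z')d\tau'\Big)\Phi(y+\tau v',z')\,d\tau .
\]
With $l=\tau|v'|$ we have $g(z')d\tau=\kappa\,dl$. Since the flight is complete, \eqref{frozen} gives
\[
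\mathcal U(s,y,z')\ge e^{-6\e a/\eta}|z'|^\beta P\phi(y,\hat z').
\]
Lemma \ref{K}(i), the first inequality in \eqref{frozen}, and the choice of $\e$ now yield
\begin{equation}\label{gen}
\iiint\Phi\,\mathcal Th\ge\iiint\tilde\Phi\,h\ge\iiint\Phi\,h .
\end{equation}

\smallskip
\textbf{Step 3.} (Iteration) Let
\[
h_0=\one_{\mathcal Z}\,e^{-N(0,t)}f_0(x-tv,z),\qquad h_{j+1}=\mathcal T\big(h_j\one_{\{|z|\ge U\}}\big).
\]
By \eqref{mild} and induction, $\sum_{j\le i}h_j\le f$ for every $i$. Each $h_j$ satisfies the restriction on the time support used in Step 2. It is also supported in $U/L\le|z|\le3W(1-1/L)^j$, so only finitely many $h_j$ are nonzero. Adding the inequalities \eqref{gen} for $h_j\one_{\{|z|\ge U\}}$, we get
\begin{equation}\label{tele}
\iiint\tilde\Phi\,h_0\le\sum_{j\ge1}\iiint_{|z|<U}\Phi\,h_j\le CU^{\beta+1}\int_{T-2\ell}^T\int_{B_a}\int_{U/L\le|z|\le U}f .
\end{equation}

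\smallskip
\textbf{Step 4.} (The incoming particles reach the cloud) The function $\psi=n\,\K P\phi(x,\hat z)$ is bounded. The set $\mathcal S$ is invariant under $O(3)$, so Lemma \ref{K}(ii) and $[P\phi]>0$ show that the mean of $\psi$ over $\mathcal Z$ is at least some $c_2>0$, independent of $W,H,\ell$.

On $\mathcal S$ we have $\nu[f]\le C(W\rho+A)$. The mean of $\rho(s,x-(t-s)v)$ over $W\le|v|\le2W$ is at most $CA\min\{1,(W(t-s))^{-3}\}$. Integrating in $s$, we see that the mean of $N(0,t)$ over $\mathcal Z$ is at most $CA(1+T)$. By Chebyshev's inequality, the mean of $e^{-N(0,t)}\psi$ over $\mathcal Z$ is then bounded below by a positive constant. Hence \eqref{beam} gives
\[
\iiint\tilde\Phi\,h_0\ge c\,\ell\,\xi\,|\mathcal S|\,W^{\beta+1}.
\]
Combining this with \eqref{tele} proves \eqref{casc}.
\end{proof}

\section{Local-in-time existence in $L^\infty$}\label{sec:local}

For a given $f\ge0$, define
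\[
\mathcal L_fh(t,x,z)=\int_0^te^{-N(s,t)}\,2Q_>(h,f)(s,x-(t-s)v,z)\,ds .
\]
We will use that $w_m(x-sv,z)\le(1+s)^mw_m(x,z)$ for $s\ge0$.

\begin{lemma}\label{lin}
Let $m,k>d+1$. There are $\e_m>0$ and a function $\tilde w_m$, with $w_m\le\tilde w_m\le C_mw_m$, such that the following holds. Let $\hat t\le1$ and $\|f(t)\|_k\le A$ on $[0,\hat t\,]$. If $A\hat t\le\e_m$ and
\begin{equation}\label{thin}
\sup_{x,v}\int_0^{\hat t}|v|\,\rho[f](s,x+sv)\,ds\le\e_m,
\end{equation}
then $\mathcal L_f\tilde w_m\le\frac12\tilde w_m$. If $\delta=0$ and $m>6$, then $\mathcal L_fw_m\le\frac12(1+\theta_m)w_m$ whenever $(1+A)\hat t$ is small enough, without \eqref{thin}.
\end{lemma}

\begin{proof}
Let $\tilde w_m=w_m(1+\eta^{-3/d}\one_{\mathcal C_\eta})$, where $\eta<1$ is a new parameter. By \eqref{gain1} and \eqref{gain2},
\[
2Q_>(\tilde w_m,f)\le Cw_m(|z|\rho[f]+A),
\]
with $C$ independent of $\eta$. On $\mathcal C_\eta$ we use \eqref{nulow} and $\int_0^te^{-N(s,t)}\nu\,ds\le1$. This gives $\mathcal L_f\tilde w_m\le Cw_m$, which is at most $\frac12\tilde w_m$ once $\eta$ is small. Outside $\mathcal C_\eta$ we have $|z|\le|v|/\eta$, so $\mathcal L_f\tilde w_m\le C(\e_m/\eta+A\hat t)w_m$. It remains to choose $\e_m$ small.

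In the last case, \eqref{gain3} gives $\mathcal L_fw_m\le(1+\hat t)^m(\theta_m+CA\hat t)w_m$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{local}.}
We treat the case $D(f_0)<\e_0$ and the case $\delta=0$, $k>6$ together. In the first case set $e=1$. In the second set $e=\min\{1,(k-6)/2\}$, take $\tilde w=w$ for every exponent, and omit all conditions on the density below. Let $m=k-e$. We apply Lemma \ref{lin} with the three exponents $k$, $m$ and $d+7$, and take $\e_0=\frac12\min\{\e_k,\e_m,\e_{d+7}\}$. Let $\bar\theta<1$ be the largest of the three contraction constants.

\smallskip
\textbf{Step 1.} (An invariant set) Let $\mathcal F(f)$ be the right side of \eqref{mild}, that is,
\[
\mathcal F(f)=e^{-N(0,t)}f_0(x-tv,z)+\mathcal L_ff .
\]
Let $\mathcal A$ be the set of continuous functions on $[0,\hat t\,]\times\R^3\times\{z\}$ that satisfy
\[
0\le f\le\frac{2^k\|f_0\|_k}{1-\bar\theta}\,\tilde w_k,\qquad\rho[f](t,x)\le\rho[f_0](x)+\e_1\la x\ra^{d+1-k}.
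\]
Since $k-d-1>1$, we can fix $\e_1>0$ so that the last term has integral at most $\e_0$ along every line. Then \eqref{thin} holds on $\mathcal A$, and $\|f(t)\|_k\le A:=C\|f_0\|_k$.

Let $f\in\mathcal A$, with $\hat t$ small. The function $\mathcal F(f)$ is continuous by dominated convergence, and Lemma \ref{lin} shows that it satisfies the first bound. By \eqref{gain1} we have $Q_+(f,f)\le CA^2w_{k-1}$, so
\[
\rho[\mathcal F(f)](t,x)\le\int f_0(x-tv,z)\,dz+CA^2\,\hat t\,\la x\ra^{d+1-k}.
\]
As $t\to0$, the integral converges to $\rho[f_0](x)$ locally uniformly, and it is bounded by $CA\la x\ra^{d-k}$. Thus the second bound is preserved if $\hat t$ is small.

\smallskip
\textbf{Step 2.} (Contraction) Let $f,\tilde f\in\mathcal A$ and $h=f-\tilde f$. The difference $\mathcal F(f)-\mathcal F(\tilde f)$ solves the transport equation with absorption $\nu[f]$, zero initial value, and source
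\[
2Q_>(h,f)+2Q_>(\tilde f,h)-\nu[h]\mathcal F(\tilde f).
\]
The first term contributes $\mathcal L_fh$. By \eqref{gain1} and \eqref{g}, the other two are bounded by
\[
CA\|h\|_m\,w_k\big(1+|z|\la x\ra^{d-m}\big).
\]
The integral of this bound along a characteristic is at most $CA\hat t^{\,e}w_m\sup_t\|h\|_m$. This is immediate when $e=1$. When $\delta=0$, it follows from
\[
\int_0^{\hat t}|v|\la x+sv\ra^{3-m}ds\le C\min\{1,\hat t|v|\}\le C(\hat t|v|)^e .
\]
So $\mathcal F$ is a contraction for the norm $\sup|h|/\tilde w_m$, with constant $\bar\theta+CA\hat t^{\,e}<1$. The set $\mathcal A$ is complete for this norm, and we obtain a solution $f$.

The same estimate gives Lipschitz dependence on the data in $X_m$. It uses \eqref{thin} only for $f$, and not for $\tilde f$. Applied on successive short intervals, it therefore shows that any other solution bounded in $X_k$ coincides with $f$.

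\smallskip
\textbf{Step 3.} (Admissibility) Take $\hat t\le T$. Multiply $f_0$ by continuous, compactly supported cutoffs increasing to $1$, so that the truncated data converge in $X_m$. The same set $\mathcal A$ and the same $\hat t$ serve for all of them. By Lemma \ref{lin} with exponent $d+7$, for each truncated datum the iterates starting from $0$ are bounded in $X_{d+7}$. For the corresponding solution, the gain and loss terms are thus integrable against $\la x,z\ra^2$, and \eqref{laws} follows from \eqref{weak}.

These solutions converge to $f$ in $X_m$, so the virial inequality passes to the limit by Fatou's lemma. No mass is lost in the limit. Indeed, the virial inequality makes the mass of $\{\Psi_T(t)>R_*\}$ uniformly small for large $R_*$, and $w_k$ is integrable on the complement of this set. \qed

\medskip
If $\|f_0\|_k$ is small, then \eqref{thin} follows from the pointwise bound alone, and the proof works with $\hat t=1$. By iteration, for any given $T$, all sufficiently small data have a solution on $[0,T]$.

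\section{Finite-time blow-up in $L^\infty$}

\noindent\textbf{Proof of Theorem \ref{main}.}
Take $\beta=2-b/2$ and $c_0=1/(4C_\beta)$. Suppose that $f$ is an admissible solution on $[0,T]$. Let
\[
m_0=\iint f_0,\qquad\mathcal V=\iint f_0\Psi_T(0),\qquad a^2=\frac{2\mathcal V}{m_0}.
\]
Since $\Psi_T(T)=|x|^2$, it follows from \eqref{laws} and \eqref{virial} that
\[
\int_{B_a}\rho[f](T,x)\,dx\ge m_0-\frac{\mathcal V}{a^2}=\frac{m_0}2>C_\beta a^2 .
\]
Hence Lemma \ref{cascade} applies. For $(t,x,z)\in\mathcal Z$, the initial position $x_0=x-tv$ satisfies
\begin{equation}\label{geom}
|x_0+Tv|\le a+4\ell W,\qquad|x_0\times v|\le a|v| .
\end{equation}

(a) Assume that $f$ is bounded in $X_k$. Fix $\sigma>1$, and take
\[
W=\sigma U,\qquad\ell=C_1/U,\qquad H=W^2 .
\]
By \eqref{geom}, we have $(x_0,z)\in\Omega_1$ when $U$ is large, depending on $\sigma$. So \eqref{beam} holds with $\xi=cW^{-k}$. The left side of \eqref{casc} is at most $C\ell U^{d-k}$, and $|\mathcal S|=cW^d$. We obtain
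\[
\sigma^{\beta+1+d-k}\le C,
\]
with $C$ independent of $\sigma$. The exponent equals $b(d-1)>0$, so this fails for large $\sigma$.

(b) For large $W$, take
\[
\ell=\frac{W^{-b}}8,\qquad U=\frac{C_1}\ell=8C_1W^b,\qquad H=\frac{W^{2-2b}}{4T^2}.
\]
By \eqref{geom}, we have $(x_0,z)\in\Omega_2$, so \eqref{beam} holds with $\xi=cW^{-k}$. Now $|\mathcal S|=cW^{d-b\delta}$. By \eqref{freq}, the left side of \eqref{casc} is at most $C\ell/U$. Therefore
\[
W^{\,d-k-b\delta+(1-b)(\beta+1)+b}\le C .
\]
Since $d+3-k=b(\delta+\frac52)$ and $\beta=2-b/2$, the exponent equals $b^2/2>0$. Letting $W\to\infty$ gives a contradiction. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.}
Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $T\ge1$, consider the converging cloud
\[
f_c=AT^\delta\chi(|v|^2)\,\chi(|x+Tv|^2)\,\chi(T^2I),
\]
where the last factor is omitted if $\delta=0$. Its mass and $\iint f_c\Psi_T(0)$ are both constant multiples of $A$, with constants independent of $T$. So \eqref{virial} holds for large $A$. Moreover, $\rho[f_c]\le CAT^{-3}\one_{\{|x|\le3T\}}$, and hence $D(f_c)\le CAT^{-2}<\e_0$ for large $T$.

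(a) Both conditions are open in $Y_k$, because $D(f)\le C\|f\|_k$. The smooth function
\[
h_T=(1+|z|^2)^{-k/2}\,\chi\Big(\frac{|x+Tv|^2}{\log^2(2+|z|^2)}\Big)
\]
has a full tail on $\Omega_1$. It belongs to $Y_k$, since $\la x,z\ra\le C(1+|z|)$ on its support and $k>d+2$. Adding a small multiple of $h_T$ shows that data with a full tail on $\Omega_1$ are dense. They form an open set, because $w_k\le|z|^{-k}$. Theorems \ref{local} and \ref{main}(a) apply to these data, which include $f_c+\e h_T$ for small $\e>0$.

(b) For large $R_*$, let
\[
\tilde h=|z|^{-k}\Big(1-\chi\Big(\frac{|z|^2}{R_*^2}\Big)\Big)\chi\Big(\frac{|x\times v|^2}{|v|^2\log^2|z|}\Big)\chi\Big(\frac{\Psi_T(0)}{|z|^{2-2b}}\Big),
\]
where we choose $\chi\le1$. This function is smooth, belongs to $X_k$, and has a full tail on $\Omega_2$. On the part of its support where $|z|\sim W$, the variable $z$ ranges over a set of measure $O(W^{d-b\delta})$. For each such $z$, the point $x+Tv$ lies in a cylinder of volume $O(W^{1-b}\log^2W)$. This part therefore contributes at most
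\[
CW^{d+3-k-b(\delta+3)}\log^2W=CW^{-b/2}\log^2W
\]
to $\iint\tilde h(1+\Psi_T(0))$. The sum over dyadic $W$ is finite. So Theorems \ref{local} and \ref{main}(b) apply to $f_c+\e\tilde h$ for small $\e>0$.

(c) The functions $h_T$ with $T\le1$ are bounded in $Y_k$. Let
\[
f_0=A\chi(|x|^2+|z|^2)+\sum_{j\ge1}2^{-j}h_{1/j}.
\]
If $A$ is large, then \eqref{virial} holds for every $T\le1$. Theorem \ref{main}(a) then applies with $T=1/j$ for every $j$. \qed

\begin{thebibliography}{99}

\bibitem{BCGJVY} J.~Bedrossian, J.~Chen, M.~P. Gualdani, S.~Ji, V.~Vicol, and J.~Yang. Finite time singularities in the Landau equation with very hard potentials. arXiv:2602.05981, 2026.

\bibitem{BT} N.~Bellomo and G.~Toscani. On the Cauchy problem for the nonlinear Boltzmann equation: global existence, uniqueness and asymptotic stability. \emph{J. Math. Phys.}, 26:334--338, 1985.

\bibitem{BMM} E.~Ben-Naim, B.~Machta, and J.~Machta. Power-law velocity distributions in granular gases. \emph{Phys. Rev. E}, 72:021302, 2005.

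\bibitem{Birkhoff} G.~Birkhoff. Extensions of Jentzsch's theorem. \emph{Trans. Amer. Math. Soc.}, 85:219--227, 1957.

\bibitem{BL} C.~Borgnakke and P.~S. Larsen. Statistical collision model for Monte Carlo simulation of polyatomic gas mixture. \emph{J. Comput. Phys.}, 18:405--420, 1975.

\bibitem{BDLP} J.-F. Bourgat, L.~Desvillettes, P.~Le~Tallec, and B.~Perthame. Microreversible collisions for polyatomic gases and Boltzmann's theorem. \emph{European J. Mech. B Fluids}, 13:237--254, 1994.

\bibitem{BG} M.~Briant and Y.~Guo. Asymptotic stability of the Boltzmann equation with Maxwell boundary conditions. \emph{J. Differential Equations}, 261:7000--7079, 2016.

\bibitem{Corngold} N.~R. Corngold. Time-dependent collision cascades. \emph{Phys. Rev. A}, 39, 1989.

\bibitem{DiPL} R.~J. DiPerna and P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. \emph{Ann. of Math.}, 130:321--366, 1989.

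\bibitem{DV} M.~D. Donsker and S.~R.~S. Varadhan. On a variational formula for the principal eigenvalue for operators with maximum principle. \emph{Proc. Natl. Acad. Sci. USA}, 72:780--783, 1975.

\bibitem{DHWY} R.~Duan, F.~Huang, Y.~Wang, and T.~Yang. Global well-posedness of the Boltzmann equation with large amplitude initial data. \emph{Arch. Ration. Mech. Anal.}, 225:375--424, 2017.

\bibitem{DLpoly} R.~Duan and Z.~Li. Global bounded solutions to the Boltzmann equation for a polyatomic gas. \emph{Internat. J. Math.}, 34:2350036, 2023.

\bibitem{Glassey} R.~T. Glassey. On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations. \emph{J. Math. Phys.}, 18:1794--1797, 1977.

\bibitem{GHS} W.~Golding, C.~Henderson, and L.~Silvestre. Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations. arXiv:2605.20426, 2026.

\bibitem{GMM} M.~P. Gualdani, S.~Mischler, and C.~Mouhot. Factorization of non-symmetric operators and exponential $H$-theorem. \emph{M\'em. Soc. Math. Fr.}, 153, 2017.

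\bibitem{HJKLP} L.~He, J.-C. Jiang, J.-I. Kim, D.~Lee, and S.~Park. A kinetic concentration criterion for large-data Boltzmann dynamics. arXiv:2610.12093, 2026.

\bibitem{IS} R.~Illner and M.~Shinbrot. The Boltzmann equation: global existence for a rare gas in an infinite vacuum. \emph{Comm. Math. Phys.}, 95:217--226, 1984.

\bibitem{JSWZZ} N.~Jiang, F.~Shao, D.~Wei, Z.~Zhang, and K.~Zhou. On blow-up for the cut-off Boltzmann equation with very hard potentials. arXiv:2611.02970, 2026.

\bibitem{KoSon} G.~Ko and S.-j. Son. Global stability of the Boltzmann equation for a polyatomic gas with initial data allowing large oscillations. arXiv:2407.13192, 2024.

\bibitem{LW} X.~Lu and B.~Wennberg. Solutions with increasing energy for the spatially homogeneous Boltzmann equation. \emph{Nonlinear Anal. Real World Appl.}, 3:243--258, 2002.

\bibitem{OpenAI} OpenAI. Nonuniqueness with local conservation for the hard-sphere Boltzmann equation. Preprint, 2026.

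\bibitem{Perthame} B.~Perthame. Time decay, propagation of low moments and dispersive effects for kinetic equations. \emph{Comm. Partial Differential Equations}, 21:659--686, 1996.

\bibitem{Vlad} V.~S. Vladimirov. Mathematical problems in the one-velocity theory of particle transport. \emph{Trudy Mat. Inst. Steklov}, 61, 1961.

\bibitem{Zhu} Y.~Zhu. Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one. arXiv:2612.02164, 2026.

\end{thebibliography}

\end{document}
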